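\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\se}{\mathsf e}
\newcommand{\sG}{\mathsf G}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\sn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}

\title{The tilted Discrete Gaussian model.\\
Scaling limit at all temperatures in a weak generic potential}
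\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The two-dimensional Discrete Gaussian model with non-integer slope is expected to scale to
a Gaussian free field at every temperature, with stiffness given by the Hessian of the surface tension.
We prove this in the presence of a generic slowly varying potential which vanishes in the limit.
The result holds at every temperature, for almost every point of the rounded part of the
crystal shape.

The proof needs no expansion, exact solution or reflection positivity. It combines
stochastic localisation and the FKG inequality with the observation that lattice translations of a curved
surface act on its fluctuations as a continuous group of shifts.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

The Discrete Gaussian model is the basic integer-valued model of a crystal surface.
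Bauerschmidt, Park and Rodriguez \cite{BPR1,BPR2} proved that on $\Z^2$, at zero slope and high
temperature, it scales to a Gaussian free field. At low temperature the horizontal surface is
localised. A tilted surface, in contrast, is expected to have Gaussian free field fluctuations at
\emph{every} temperature; see \cite{Sheffield,Velenik} for background.
In this article we prove this prediction in the sense of quasi-averages: the surface is placed in a weak
external potential which is removed in the limit.

\subsection{Tilted surfaces in a weak potential}

Let $V\in C^2(\R)$ be even, with $V(0)=0$ and $0<\inf V''\le\sup V''<\infty$.
The \emph{Discrete Gaussian model} at temperature $\beta\in(0,\infty)$ is the case $V(s)=s^2/(2\beta)$.
For $h:\Z^2\to\Z$, let $H_n(h)$ be the sum of $V(h_x-h_{x'})$ over the nearest-neighbour edges
of $Q_n=\{0,\dots,n-1\}^2$. A translation-invariant law $\mu$ of the gradient $\nabla h$ has
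slope $\mu(\nabla h(0))\in\R^2$ and specific free energy
\begin{equation}
 s(\mu)=\lim_{n\to\infty}n^{-2}s_n(\mu),\qquad s_n(\mu)=\mu(H_n)-\Ent_\mu(\nabla h|_{Q_n}),
\end{equation}
where $\Ent$ is the Shannon entropy. The \emph{surface tension} $\sigma(u)$ is the minimum of $s(\mu)$ over
the laws of slope $u$. It is strictly convex \cite{Sheffield}, so its Legendre transform
$\sigma^*(\tau)=\sup_u(\tau\cdot u-\sigma(u))$ is $C^1$. Up to sign, the graph of $\sigma^*$ is the equilibrium
crystal shape.

We call a slope $u$ \emph{regular} if $u\notin\Q^2$ and $\sigma$ has a second-order Taylor expansion at $u$
with positive definite Hessian. We then write
\begin{equation}
 A=D^2\sigma(u),\qquad \cA=-\nabla\cdot A\nabla .
\end{equation}

Let $\Lambda=\Z^2/L\Z^2$ and $u_L=\lfloor Lu\rfloor/L$. Let $\Omega_L$ be the set of $h:\Z^2\to\Z$ for which
$h_x-u_L\cdot x$ is $L\Z^2$-periodic, and let $H(h)=\sum_{x\in\Lambda}\sum_{i=1}^2V(h_{x+e_i}-h_x)$.
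Given $M\ge1$, $\delta>0$ and a smooth function $g$ on $\T^2=\R^2/\Z^2$, define
\begin{equation}\label{e:model}
 \avg{F}\propto\sum_{h\in\Omega_L}F(h)\,e^{-H(h)-\frac{\eps^2}{2}\sum_{x\in\Lambda}(h_x-\psi_x)^2},
 \qquad \eps=\frac ML,\qquad \psi_x=u_L\cdot x+\delta L\,g(x/L).
\end{equation}
Thus the interaction is unchanged, and a small mass $\eps$ ties the surface to a profile of slope
$u+O(\delta)$. The parameter $M$ is the size of the torus in units of the length $1/\eps$.

The profile is generic in the following sense. Let $(\chi_j)$ be the real Fourier basis of
$L^2(\T^2)$, and set
\begin{equation}\label{e:g}
 g=g_0+\sum_j a_jN_j\chi_j .
\end{equation}
Here $g_0\in C^\infty(\T^2)$ is arbitrary, the $N_j$ are independent standard Gaussians, and the $a_j>0$
decay faster than any power of the frequency. They may be as small as one wishes.
We observe the surface near the point $Lp$, where $p$ is uniform on $\T^2$ and independent of $g$.
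Expectation over $(g,p)$ is denoted by $\E$.

\subsection{Main results}

For $f\in C_c^\infty(\R^2)$ and $r>0$, the fluctuation field at scale $1/r$ is
\begin{equation}
 \Phi_r(f)=r^2\sum_{x\in\Z^2}f\big(r(x-Lp)\big)\big(h_x-\avg{h_x}\big).
\end{equation}
Let $\cF_n$ be the set of smooth $f$ supported in $[-n,n]^2$ with $\|f\|_{C^3}\le n$.

\begin{theorem}\label{thm:main}
Let $V$ be as above and let $u$ be a regular slope. Then, for every $n$,
\begin{equation}\label{e:main}
 \lim_{M\to\infty}\ \limsup_{\delta\to0}\ \limsup_{L\to\infty}\ \sup_{f\in\cF_n}
 \E\Big|\log\avg{e^{\Phi_\eps(f)}}-\tfrac12\big(f,(1+\cA)^{-1}f\big)_{\R^2}\Big|=0 .
\end{equation}
\end{theorem}

The absolute value is inside the expectation, so the statement concerns the thermal fluctuations for a
typical \emph{fixed} profile. Below the scale $1/\eps$ the mass is not seen, and one obtains the massless field.

\begin{theorem}\label{thm:massless}
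Under the same assumptions, there are $M_L\to\infty$, $\delta_L\to0$ and $r_L\to0$, with $M_L/L=o(r_L)$,
such that for all $f\in C_c^\infty(\R^2)$ with $\int f\,dx=0$,
\begin{equation}
 \E\Big|\log\avg{e^{\Phi_{r_L}(f)}}-\tfrac12\big(f,\cA^{-1}f\big)_{\R^2}\Big|\to0\qquad(L\to\infty).
\end{equation}
\end{theorem}

The only hypothesis of these theorems is on the surface tension.
For the Discrete Gaussian model it holds almost everywhere on the crystal shape, away from the
points of integer slope.

\begin{proposition}\label{prop:regular}
Consider the Discrete Gaussian model at any $\beta\in(0,\infty)$. For Lebesgue-almost every
$\tau\in\R^2$, the slope $\nabla\sigma^*(\tau)$ either belongs to $\Z^2$ or is regular. The regular slopes
have positive measure in every non-empty open subset of $\R^2$.
\end{proposition}

We briefly compare with earlier work. At zero slope, delocalisation at high temperature is due to
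Fr\"ohlich and Spencer \cite{FS}. The scaling limit of \cite{BPR1,BPR2} was recently extended to the entire
rough phase in \cite{OpenAI}; see also \cite{DKLM} for the six-vertex model.
For tilted surfaces, Sheffield \cite{Sheffield} proved qualitative roughness at all temperatures and all non-integer
slopes. At high temperature, delocalisation at every slope was shown in \cite{LO}, and logarithmic delocalisation in \cite{OS}.
Gaussian limits at non-zero slope are known for dimers \cite{KOS} and weakly interacting dimers \cite{GMT}.
Laslier and Lubetzky obtained them at low temperature, first for the solid-on-solid model with an added
potential \cite{LL1}, and then for the solid-on-solid model and the Ising interface themselves \cite{LL2}.
These scaling limits at non-zero slope rely on the exact solution of the dimer model or on expansions around it.
For real-valued uniformly convex models, the limit is due to Naddaf and Spencer \cite{NS}, and its covariance is
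identified with the Hessian of the surface tension in \cite{AW}. That theory uses the
symmetry $h\mapsto h+c$, $c\in\R$, which is absent here.

We stress what is not proved. The potential cannot be omitted from our argument, so we do not obtain the scaling
limit of the exactly planar Gibbs state of slope $u$. Although the slope of $\psi$ tends uniformly to $u$,
its deviation from a plane is large on the scale of observation, and we make use of this curvature.
Theorem~\ref{thm:main} is therefore closest to the prediction of Kenyon and Okounkov \cite{KO} for
fluctuations around curved limit shapes, in a local form. Rational slopes are not covered either.

\subsection{Outline of the paper}

In Section~\ref{sec:loc} we introduce the stochastic localisation of the measure and reduce both theorems
to a single estimate, Theorem~\ref{thm:defect}. Section~\ref{sec:thermo} derives the consequences of the
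variational principle that we need. The main new step is the Ward identity of Section~\ref{sec:ward}, from which
Theorem~\ref{thm:defect} is deduced in Section~\ref{sec:defect}. Proposition~\ref{prop:regular} is proved in
Appendix~\ref{app:regular}.

Stochastic localisation is due to Eldan \cite{Eldan}. We use it in the form of \cite{EM}; see \cite{BBD} for its
relation to the Polchinski flow. Combining a small generic perturbation with convexity of the free energy
is an idea from spin glasses \cite{GG}. Comparing a surface with its lattice translates
is classical in Aubry--Mather theory \cite{Moser}, and is also central to \cite{Sheffield}.

\subsection{Notation}

A function $a$ on $\T^2$ is identified with $x\mapsto a(x/L)$ on $\Lambda$. The operators $\cA$ and
$R_t=(t+\cA)^{-1}$ are always applied on $\T^2$, before this restriction. On $\Lambda$ we use
$(a,b)=L^{-2}\sum_x\overline{a_x}b_x$ and $\|a\|^2=(a,a)$, and we write $\nabla_ia(x)=a(x+e_i)-a(x)$.
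For $k\in2\pi\Z^2$, let $\se_k(\theta)=e^{ik\cdot\theta}$ and $\lambda_k=k\cdot Ak$. We set
\begin{equation}
 t_0=M^2,\qquad \bar g=t_0R_{t_0}g,\qquad \Lim=\limsup_{\delta\to0}\,\limsup_{L\to\infty}.
\end{equation}
Since $\bar g$ is the convolution of $g$ with a probability measure, $\|\bar g\|_{C^j}\le\|g\|_{C^j}$.
Unless stated otherwise, $X\to X_\infty$ and $X=X_\infty+o(1)$ mean $\Lim|X-X_\infty|=0$, with $M$ fixed.
Constants $c$ do not depend on $L$, $\delta$ or $M$.

\section{Stochastic localisation}\label{sec:loc}

\subsection{A priori bounds}

Write $\varphi_x=h_x-u_L\cdot x$. For $t\ge1$ and $y\in\R^\Lambda$, let $\avg\cdot_{t,y}$ be the probability measure on $\Omega_L$ with weights
\begin{equation}\label{e:ty}
 \exp\big(-H(h)+(y,\varphi)-\tfrac t2\|\varphi\|^2\big).
\end{equation}
The model \eqref{e:model} is $\avg\cdot_{t_0,y_0}$ with $y_0=t_0\delta Lg$. Let $m_t(y)=\avg\varphi_{t,y}$.
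Its derivative in $y$ is the covariance operator $C=C_t(y)$, given by
\[
 (Ca)(x)=L^{-2}\sum_{x'}C(x,x')a(x'),\qquad C(x,x')=\Cov_{t,y}(\varphi_x,\varphi_{x'}).
\]
For $z\in\Z^2$ and $n\in\Z$, the map $h\mapsto h(\cdot+z)-n$ preserves $\Omega_L$ and $H$. Hence, with $\gamma=u_L\cdot z-n$,
\begin{equation}\label{e:translate}
 \varphi\sim\avg\cdot_{t,y}\quad\Longrightarrow\quad
 \varphi(\cdot+z)+\gamma\sim\avg\cdot_{t,\,y(\cdot+z)+t\gamma}.
\end{equation}

\begin{lemma}\label{lem:apriori}
For all $t\ge1$ and $y,y'\in\R^\Lambda$:
\begin{enumerate}
\item[(i)] $C_t(y)$ has non-negative entries, and $\|m_t(y)-m_t(y')\|_\infty\le\lceil\|y-y'\|_\infty/t\rceil$;
\item[(ii)] $\avg{e^{(a,\varphi-m_t(y))}}_{t,y}\le3$ for real $a$ with $\|a\|_\infty\le1$;
\item[(iii)] $C_t(y)$ has operator norm at most $3$, both for $\|\cdot\|$ and for $\|\cdot\|_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $V$ is convex, \eqref{e:ty} satisfies the FKG lattice condition. Thus the entries of $C_t(y)$ are non-negative and $m_t$
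is increasing. Also $m_t(y+t)=m_t(y)+1$ by \eqref{e:translate}. This gives (i).
The logarithm of the expectation in (ii) is $\int_0^1(a,m_t(y+sa)-m_t(y))\,ds\le1$.
For (iii), let $X=(1,\varphi-m_t(y))$. By (i) and (ii),
\[
 |\Cov(\varphi_x,e^{\pm X})|=\avg{e^{\pm X}}\,|m_t(y\pm1)_x-m_t(y)_x|\le3 .
\]
As $\sinh X-X$ is increasing, FKG gives $(C1)(x)=\Cov(\varphi_x,X)\le\Cov(\varphi_x,\sinh X)\le3$.
This suffices, because $C$ is symmetric with non-negative entries.
\end{proof}

\subsection{The localisation process}

Fix $g$. Sample $\varphi$ from $\avg\cdot_{t_0,y_0}$, and let $B$ be an independent standard Brownian motion in the
Euclidean space $(\R^\Lambda,(\cdot,\cdot))$. For $t\ge t_0$ set
\begin{equation}
 Y_t=y_0+(t-t_0)\varphi+B_{t-t_0},\qquad C_t=C_t(Y_t).
\end{equation}
We write $\bE$ for the expectation over $(\varphi,B)$. From now on $\E$ includes $\bE$.

By Bayes' formula, the law of $\varphi$ given $(Y_s)_{s\le t}$ is $\avg\cdot_{t,Y_t}$. Thus $m_t(Y_t)$ is a martingale, and by
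It\^o's formula its quadratic covariation is $C_t^2\,dt$. The law of total covariance gives
\begin{equation}\label{e:riccati}
 C_{t_0}=\bE C_T+\int_{t_0}^T\bE C_t^2\,dt .
\end{equation}
For a Gaussian field with stiffness $A$ one would have $C_t=R_t$. We measure the failure of this relation,
in the direction of a smooth function $v$, by the \emph{defect}
\begin{equation}
 D_T(v)=\int_{t_0}^T\bE\|C_t(t+\cA)v-v\|^2\,dt .
\end{equation}
Let $w_t=(t+\cA)v$. By \eqref{e:riccati}, $\frac d{dt}\bE(w_t,C_tw_t)=\|v\|^2-\bE\|C_tw_t-v\|^2$. Therefore
\begin{equation}\label{e:defect}
 D_T(v)=\Big[(w_t,v)-\bE(w_t,C_tw_t)\Big]_{t=t_0}^{t=T}.
\end{equation}

\subsection{Strategy}

The defect of a plane wave with $|k|$ of order $M$ could a priori be of order $M^2$.
The rest of the paper shows that it is smaller.

\begin{theorem}\label{thm:defect}
For every $k\in2\pi\Z^2$ one has $\Lim\E D_{2t_0}(\se_k)\le2M^2+\lambda_k$. For every $K_0<\infty$,
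\begin{equation}
 \lim_{M\to\infty}\ \max_{|k|\le K_0M}\ M^{-2}\Lim\E D_{2t_0}(\se_k)=0 .
\end{equation}
\end{theorem}

The proof has three steps. First, convexity of the free energy in $g$ shows that the \emph{mean} $\E C_{t_0}$ converges to $R_{t_0}$.
This says nothing about Gaussianity. However, by \eqref{e:riccati} and FKG, the entries of $\E C_t$ decrease in $t$, so
it shows that all the $C_t$ have short range.

Second, a lattice translation by $z$ raises the surface by approximately $u\cdot z+\delta z\cdot\nabla\bar g$.
Since $u$ is irrational and $\delta$ is small, these shifts approximate, modulo integers, every linear combination of
$1$, $\partial_1\bar g$ and $\partial_2\bar g$. We deduce that these three functions have no defect.

Third, $tC_t$ is then asymptotically a Markov kernel. Since $\nabla\bar g$ is a local coordinate almost everywhere,
this kernel has negligible drift. By \eqref{e:defect}, this determines its mean second moment, and the inequality
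$1-\cos s\le s^2/2$ then bounds the defect at all frequencies.

\subsection{Conclusion of the argument}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:defect}]
Let $f\in\cF_n$, so that $|\hat f(k)|\le c(1+|k|)^{-3}$. Then $\Phi_\eps(f)=(w,\varphi-\avg\varphi)$, where
\[
 w=M^2\sum_{j\in\Z^2}f\big(M(\cdot-p+j)\big)=\sum_{k\in2\pi\Z^2}\hat f(k/M)\,e^{-ik\cdot p}\,\se_k .
\]
For $t\ge t_0$ and large $L$, we have $\|w\|\le cM$ and $\|R_tw\|\le c/M$. Let $\Delta_t=C_tw-R_tw$.
Averaging over $p$ removes the cross terms in $\|\Delta_t\|^2$. By Lemma~\ref{lem:apriori}(iii) and Fatou's lemma,
\begin{equation}
 \Lim\int_{t_0}^{2t_0}\E\|\Delta_t\|^2\,dt
 \le c\sum_k\frac{\Lim\E D_{2t_0}(\se_k)}{(1+|k|/M)^{6}(M^2+\lambda_k)^2}=:\kappa_M^2 .
\end{equation}
By Theorem~\ref{thm:defect}, $\kappa_M$ tends to $0$ as $M\to\infty$. Next, by \eqref{e:riccati} and $\partial_tR_t=-R_t^2$,
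\[
 (w,C_{t_0}w)-(w,R_{t_0}w)=\bE(w,\Delta_t)+\int_{t_0}^t\bE\big[\|\Delta_s\|^2+2(\Delta_s,R_sw)\big]\,ds+o(1).
\]
Averaging over $t\in[t_0,2t_0]$ and using the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{e:var}
 \Lim\E\big|(w,C_{t_0}w)-(w,R_{t_0}w)\big|\le c\kappa_M+\kappa_M^2 .
\end{equation}

To pass to the Laplace transform, note that for real $a$,
\[
 \log\avg{e^{(a,\varphi-\avg\varphi)}}=\int_0^1(1-s)\,\big(a,C_{t_0}(y_0+sa)a\big)\,ds .
\]
The field $y_0+sa$ corresponds to the profile $g+sa/(t_0\delta L)$. If $a$ is a trigonometric polynomial, then the law of this
profile converges in total variation to that of $g$ as $L\to\infty$. The integrand is bounded, so
\[
 \E\big|\log\avg{e^{(a,\varphi-\avg\varphi)}}-\tfrac12(a,R_{t_0}a)\big|
 \le\tfrac12\E\big|(a,C_{t_0}a)-(a,R_{t_0}a)\big|+o(1).
\]
By Lemma~\ref{lem:apriori}(iii), both expectations are locally Lipschitz in $a$ for $\|\cdot\|_\infty$, uniformly in $L$ and $\delta$.
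The inequality therefore extends to $a=w$, by truncating the Fourier series. Since $\cF_n$ is precompact for $\|\cdot\|_\infty$,
the same Lipschitz bound allows us to take the supremum over $f\in\cF_n$ inside $\Lim$.
Finally, $(w,R_{t_0}w)\to\sum_k|\hat f(k/M)|^2/(M^2+\lambda_k)$. As $M\to\infty$, this Riemann sum converges to
$(f,(1+\cA)^{-1}f)_{\R^2}$, uniformly on $\cF_n$. With \eqref{e:var}, this proves \eqref{e:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:massless}]
For each integer $j$, Theorem~\ref{thm:main} provides $M_j\ge j$, $\delta_j\le1/j$ and $L_j\ge j^2M_j$ such that the
expectation in \eqref{e:main} is at most $1/j$ for $f\in\cF_{j^6}$ and $L\ge L_j$. We may take $L_j$ increasing.
For $L_j\le L<L_{j+1}$, use the parameters $M_j$, $\delta_j$ and $r_L=jM_j/L$.
Then $\Phi_{r_L}(f)=\Phi_\eps(f_j)$ with $f_j=j^2f(j\,\cdot)$, and $f_j\in\cF_{j^6}$ for large $j$.
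Moreover $(f_j,(1+\cA)^{-1}f_j)_{\R^2}=(f,(j^{-2}+\cA)^{-1}f)_{\R^2}$, which tends to $(f,\cA^{-1}f)_{\R^2}$ as $j\to\infty$.
\end{proof}

\section{Free energy and local equilibrium}\label{sec:thermo}

We use the following results of Sheffield \cite[Chapters 2--4, 6, 8 and Theorem 9.1.1]{Sheffield}.
In his terminology, $V$ defines an isotropic simply attractive potential.

\begin{theorem}[Sheffield]\label{thm:sheffield}
The surface tension is finite and strictly convex on $\R^2$. For each $\xi\in\R^2$:
\begin{enumerate}
\item[(i)] exactly one translation-invariant law $\mu_\xi$ of slope $\xi$ satisfies $s(\mu_\xi)=\sigma(\xi)$, and it is a gradient
Gibbs measure with trivial tail;
\item[(ii)] if $Z_n(\xi)$ is the sum of $e^{-H_n(h)}$ over the $h:Q_n\to\Z$ equal to $\lfloor\xi\cdot x\rfloor$ on the boundary of $Q_n$,
then $\limsup_n(-n^{-2}\log Z_n(\xi))\le\sigma(\xi)$.
\end{enumerate}
\end{theorem}

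\subsection{Consequences of the variational principle}

Let $e^{-F(g)}$ be the normalising constant in \eqref{e:model}.

\begin{proposition}\label{prop:thermo}
Fix $M$ and a smooth $g$.
\begin{enumerate}
\item[(a)] $\delta^{-2}\big(L^{-2}F(g)-\sigma(u)\big)\to\frac{t_0}2\int_{\T^2}g\,(g-\bar g)$.
\item[(b)] There are sets $\sG\subset\Lambda$, depending on $L$ and $\delta$, such that the connected components of $\Lambda\setminus\sG$
have size bounded independently of $L$, and such that $\bar\varphi=\avg{\varphi\mid h|_\sG}$ satisfies
\begin{equation}\label{e:smoothmean}
 \delta^{-2}\avg{\|\nabla_i\bar\varphi-\delta\,\partial_i\bar g\|^2}\to0\qquad(i=1,2).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
In Steps 1 and 2, $\delta$ is fixed and limits are taken as $L\to\infty$. For Lipschitz $q:\T^2\to\R$ let
\[
 I(q)=\int_{\T^2}\Big(\sigma(u+\nabla q)+\tfrac{t_0}2(q-\delta g)^2\Big).
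\]
By the Gibbs variational principle, $F(g)$ is the minimum over laws on $\Omega_L$ of the mean of
$H+\frac{t_0}2\|\varphi-\delta Lg\|^2$ minus the entropy. The minimum is attained by $\avg\cdot$.

\emph{Step 1: upper bound.} Let $q$ be piecewise affine, and pack $\Lambda$ with translates of $Q_n$. In each box on which $\nabla q$ is
constant, sample $h$ independently from the measure defining $Z_n(u+\nabla q)$. Shift it by an integer so that it is within $1$ of
$u_L\cdot x+Lq(x/L)$ at one corner. On the remaining $O(nL)$ sites, let $h$ be the integer part of this function.
For large $L$, the gradients on edges not inside a box are bounded independently of $n$, and $\varphi/L$ converges to $q$ in mean square.
Letting $L\to\infty$ and then $n\to\infty$, Theorem~\ref{thm:sheffield}(ii) gives $\limsup L^{-2}F(g)\le I(q)$.
By approximation, this holds for all Lipschitz $q$.

\emph{Step 2: lower bound and local limits.} Let $m=\avg\varphi$. By \eqref{e:translate} and Lemma~\ref{lem:apriori}(i),
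\[
 |m(x+z)-m(x)|\le\delta|z|\,\|\nabla g\|_\infty+3 .
\]
The symmetry $h_x\mapsto-h_{-x}$ shows that $m_{t_0}(0)$ vanishes at the origin, so $|m(0)|\le\delta L\|g\|_\infty+1$.
Along a subsequence, $m/L$ therefore converges uniformly to a function $q$ with Lipschitz constant at most $\delta\|\nabla g\|_\infty$.
Also $\avg{\|\varphi-m\|^2}=\operatorname{tr}C_{t_0}\le3L^2$. In particular, $\Ent(h_0)=O(\log L)$.

Pack $\Lambda$ with translates of $Q_n$, and connect the boxes and the leftover sites by a tree of $L^2/n^2+O(nL)$ edges.
Then $h$ is determined by $h_0$, the gradients in the boxes, and the gradients on these edges. On each such edge, the
mean energy minus the entropy is at least $-\log\sum_je^{-V(j)}$. By subadditivity of entropy and $V\ge0$,
\begin{equation}\label{e:subadd}
 \avg H-\Ent(h)\ge\sum_{\text{boxes }Q}s_n(\text{law of }\nabla h|_Q)-cL^2/n^2-O(nL).
\end{equation}
The same bound holds with $V/2$ in place of $V$. Together with Step 1, it shows that $\avg H=O(L^2)$.

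Consequently, for $x$ uniform in $\Lambda$, the law of $(x/L,\nabla h(\cdot+x))$ converges along a further subsequence to a measure
$d\theta\,\mu^\theta$. For almost every $\theta$, the law $\mu^\theta$ is translation-invariant. Summation by parts against smooth functions
shows that it has slope $u+\nabla q(\theta)$. Now average \eqref{e:subadd} over translations of the packing.
Since $s_n$ is a relative entropy, it is convex and lower semicontinuous. Letting $L\to\infty$, and then $n\to\infty$ by Fatou's lemma, we get
\begin{equation}\label{e:lower}
 \liminf L^{-2}\big(\avg H-\Ent(h)\big)\ge\int s(\mu^\theta)\,d\theta\ge\int\sigma(u+\nabla q).
\end{equation}
With Jensen's inequality for the mass term, this gives $\liminf L^{-2}F(g)\ge I(q)$.

By Step 1, all of these inequalities are equalities. Hence $q$ is the unique Lipschitz minimiser $q_\delta$ of $I$,
and $\mu^\theta=\mu_{u+\nabla q_\delta(\theta)}$ for almost every $\theta$. No subsequences are needed, and $\lim L^{-2}F(g)=I(q_\delta)$.
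Moreover, $\avg H-\Ent(h)$ is the sum of $\frac12\avg H$ and $\frac12\avg H-\Ent(h)$. Each of these, divided by $L^2$, has lower limit at least
the corresponding quantity for $d\theta\,\mu^\theta$, by Fatou's lemma and by \eqref{e:lower} for $V/2$ respectively.
As equality holds for the sum, the mean energy converges to that of the limit. Thus $|\nabla h(x)|^2$, with $x$ uniform, is uniformly integrable.

\emph{Step 3: proof of (a).} The functions $q_\delta/\delta$ are uniformly Lipschitz, and $\int\nabla q_\delta=0$. By the Taylor expansion of $\sigma$ at $u$,
as $\delta\to0$,
\[
 \delta^{-2}\big(I(\delta q)-\sigma(u)\big)=\tfrac12\int\big(\nabla q\cdot A\nabla q+t_0(q-g)^2\big)+o(1)
\]
for both $q=q_\delta/\delta$ and $q=\bar g$. The quadratic functional is minimised by $\bar g$, with value $\frac{t_0}2\int g(g-\bar g)$.
This proves (a). Since $A>0$, it also shows that $\nabla q_\delta/\delta$ converges to $\nabla\bar g$ in $L^2(\T^2)$.

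\emph{Step 4: proof of (b).} Fix $\delta$ and an integer $R$. Consider the grid of horizontal and vertical lines of spacing $R$, with a uniformly random
offset. Let $\Lambda\setminus\sG$ consist of the interiors of those squares of the grid that lie in $[0,L)^2$.
Since $\avg{\|\varphi\|^2}=O(L^2)$, the external force $L^{-2}(y_0-t_0\varphi)$ at a uniform site tends to $0$ in probability as $L\to\infty$.
The conditional law in a square therefore approaches the Gibbs specification without external potential.

By Step 2, including the uniform integrability, the average over offsets of $\avg{\|\nabla_i\bar\varphi-\delta\partial_i\bar g\|^2}$
converges as $L\to\infty$ to the average over offsets of
\[
 \int\mu^\theta\Big[\big(\mu^\theta[\nabla_ih(0)\mid\text{gradients along the grid}]-u_i-\delta\partial_i\bar g(\theta)\big)^2\Big]\,d\theta .
\]
For large $R$, the grid is far from the origin for most offsets. By tail triviality and backward martingale convergence,
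this average tends to $\int(\partial_iq_\delta-\delta\partial_i\bar g)^2$ as $R\to\infty$. By Step 3, that integral is $o(\delta^2)$.
It remains to choose $R=R(\delta)$ large and, for each $L$, the offset minimising the sum over $i=1,2$.
\end{proof}

\subsection{The mean covariance}

\begin{proposition}\label{prop:mean}
For every $k\in2\pi\Z^2$, one has $\E(\se_k,C_{t_0}\se_k)\to(t_0+\lambda_k)^{-1}$.
\end{proposition}

\begin{proof}
It suffices to treat a real basis function $\chi_j$. Condition on the $N_i$ with $i\ne j$, and regard
\[
 G=\tfrac{t_0}2\|g\|^2-\delta^{-2}\big(L^{-2}F(g)-\sigma(u)\big)
\]
as a function of $N=N_j$. Up to an additive constant, $(\delta L)^2G$ is the logarithm of the partition function of \eqref{e:ty} at $(t_0,y_0)$.
Hence $G''=a_j^2t_0^2(\chi_j,C_{t_0}\chi_j)$, which is bounded by Lemma~\ref{lem:apriori}(iii).
By Proposition~\ref{prop:thermo}(a), $G$ converges pointwise to $\frac{t_0^2}2\int gR_{t_0}g$. Gaussian integration by parts gives
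\[
 \E G''(N)=\E\Big[(N^2-1)\big(G(N)-(1-N)G(0)-NG(1)\big)\Big].
\]
The bound on $G''$ dominates the integrand by a multiple of $1+N^4$. By dominated convergence,
$\E(\chi_j,C_{t_0}\chi_j)\to\int\chi_jR_{t_0}\chi_j$.
\end{proof}

\section{The Ward identity}\label{sec:ward}

\begin{proposition}\label{prop:ward}
Fix $M$ and a smooth $g$. Let $v=b\cdot\nabla\bar g+b_0$, with $b\in\R^2$ and $b_0\in\R$. Then $D_T(v)\to0$ for every $T>t_0$.
\end{proposition}

\begin{proof}
Fix $t>t_0$, and put $s=t-t_0$ and
\[
 w=(t+\cA)v=t_0(b\cdot\nabla g+b_0)+sv .
\]
Since $u\notin\Q^2$, for each $\eta>0$ the set of $z\in\Z^2$ with $\operatorname{dist}(u\cdot z-b_0,\Z)<\eta$ meets every ball of sufficiently
large radius. We can thus choose $z\in\Z^2$ and $n\in\Z$, depending on $\delta$ but not on $L$, such that
$\delta z\to b$ and $\gamma:=u_L\cdot z-n\to b_0$. Define
\[
 \varphi'=\varphi(\cdot+z)+\gamma,\qquad y_0'=y_0(\cdot+z)+t_0\gamma,\qquad Y'=y_0'+s\varphi'+B_s .
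\]
By \eqref{e:translate}, $\varphi'$ has law $\avg\cdot_{t_0,y_0'}$. Consequently $\bE[\varphi'\mid Y']=m_t(Y')$.

\emph{Step 1: the laws of $Y'$ and $Y_t+w$ are at total variation distance $o(1)$.}
Let $\sG$ and $\bar\varphi$ be as in Proposition~\ref{prop:thermo}(b), and set $\bar\varphi'=\bar\varphi(\cdot+z)+\gamma$.
Write $\bar\varphi(\cdot+z)-\bar\varphi$ as a sum of $O(1/\delta)$ translated gradients. Then \eqref{e:smoothmean} and the smoothness of $g$ give
\begin{equation}\label{e:shift}
 \bE\|\bar\varphi'-\bar\varphi-v\|^2\to0,\qquad \|y_0'-y_0-t_0(b\cdot\nabla g+b_0)\|\to0 .
\end{equation}

Condition on $h|_\sG$, and let $\zeta=\varphi-\bar\varphi$. The restrictions of $\zeta$ to the components of $\Lambda\setminus\sG$ are independent and centred.
On each component, the energy extends to a function of real heights whose Hessian is bounded above and below by positive constants.
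These constants do not depend on $L$ or on the boundary values. Comparing with the lattice point nearest to the real minimiser shows
that $\zeta$ has Gaussian tails on each component, with the same uniformity.

Let $\tilde\zeta$ be a conditionally independent copy of $\zeta$. The density of the law of $s\zeta+B_s$ with respect to that of $B_s$ has second moment
\[
 \bE\big[e^{s(\zeta,\tilde\zeta)}\mid h|_\sG\big]
 =\prod_{\text{components }Q}\bE\Big[e^{sL^{-2}\sum_{x\in Q}\zeta_x\tilde\zeta_x}\Bigm| h|_\sG\Big]
 \le\big(1+O_\delta(L^{-4})\big)^{L^2},
\]
because the first-order terms vanish. The right-hand side tends to $1$ as $L\to\infty$.
Hence the conditional law of $Y_t+w$ is within $o(1)$ in total variation of that of $y_0+s\bar\varphi+w+B_s$.
In the same way, the conditional law of $Y'$ is within $o(1)$ of that of $y_0'+s\bar\varphi'+B_s$.
These two Gaussian laws have covariance $s$ times the identity, and by \eqref{e:shift} the distance between their means tends to $0$ in mean square.
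This proves the claim.

\emph{Step 2: linear response.} Let $\Psi(y)=(w,m_t(y)-\avg\varphi)$. Then $\bE\Psi(Y_t)=0$, and by \eqref{e:shift},
\[
 \bE\Psi(Y')=\bE(w,\varphi'-\varphi)=\bE(w,\bar\varphi'-\bar\varphi)=(w,v)+o(1).
\]
By Lemma~\ref{lem:apriori}(iii), $\Psi(Y')$ and $\Psi(Y_t)$ have variance at most $3\|w\|^2$, and
$|\Psi(Y_t+w)-\Psi(Y_t)|\le3\|w\|^2$. Step 1 therefore implies
\[
 \bE\big(w,m_t(Y_t+w)-m_t(Y_t)\big)=(w,v)+o(1).
\]
Apply this with $(b,b_0)$ replaced by $(rb,rb_0)$ for a fixed $r>0$, and divide by $r^2$. The third cumulant of $(w,\varphi)$ under $\avg\cdot_{t,y}$ is
bounded uniformly in $y$ and $L$, by Lemma~\ref{lem:apriori}(ii). Taylor's formula thus gives
$\Lim|\bE(w,C_tw)-(w,v)|=O(r)$. Since $r$ is arbitrary, this upper limit is $0$.

As $t>t_0$ was arbitrary, \eqref{e:defect} shows that $D_T(v)-D_t(v)\to0$ for $t_0<t<T$. Finally, $D_t(v)=O(t-t_0)$ uniformly in $L$ and $\delta$,
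by Lemma~\ref{lem:apriori}(iii).
\end{proof}

\section{Proof of Theorem~\ref{thm:defect}}\label{sec:defect}

At fixed $M$ and $T$, the defects of $1$ and $\partial_i\bar g$ are bounded by a multiple of $1+\|g\|_{C^3}^2$. By Proposition~\ref{prop:ward} and Fatou's lemma,
\begin{equation}\label{e:wardmean}
 \E D_T(1)\to0,\qquad \E D_T(\partial_i\bar g)\to0\qquad(i=1,2).
\end{equation}

Represent points $\theta\in\T^2$ in $[-\frac12,\frac12)^2$. Let $\nu_t$ be the measure on $\T^2$ to which each pair $(x,x')\in\Lambda^2$ contributes the mass
$L^{-4}\E C_t(x,x')$ at $\theta=(x'-x)/L$. Its Fourier coefficients are $\hat\nu_t(k)=\E(\se_k,C_t\se_k)\ge0$.
The entries of $C_t$ and $C_t^2$ are non-negative, so \eqref{e:riccati} gives $0\le\nu_t\le\nu_{t_0}$.
By Proposition~\ref{prop:mean}, $t_0\nu_{t_0}$ converges weakly to the law of a Brownian motion on $\T^2$ with generator $-\cA$, started at $0$ and
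stopped at an independent exponential time of rate $t_0=M^2$. Hence
\begin{equation}\label{e:fourth}
 \Lim\ \sup_{t\ge t_0}\int|\theta|^4\,\nu_t(d\theta)\le cM^{-6}.
\end{equation}
Moreover, by \eqref{e:defect} and Proposition~\ref{prop:mean},
\begin{equation}\label{e:Dk}
 \E D_T(\se_k)=(T+\lambda_k)-(T+\lambda_k)^2\,\hat\nu_T(k)+o(1).
\end{equation}
Taking $T=2t_0$ proves the first assertion of Theorem~\ref{thm:defect}. For the second, we begin with fixed frequencies.

\begin{lemma}\label{lem:drift}
Fix $k\in2\pi\Z^2$ and $K\ge2$, and let $T=KM^2$. Then $\lim_{M\to\infty}\Lim\E D_T(\se_k)=0$.
\end{lemma}

\begin{proof}
With $\theta=(x'-x)/L$ as above, and suppressing the dependence on $t$, define
\[
 \cL a(x)=L^{-2}\sum_{x'}tC_t(x,x')\big(a(x')-a(x)\big),\qquad
 \rho_j(x)=L^{-2}\sum_{x'}tC_t(x,x')\,|\theta|^j .
\]
For random time-dependent functions we use the seminorm given by $\sn a^2=\Lim\int_{t_0}^T\E\|a\|^2\,dt$.
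The first part of \eqref{e:wardmean} says that $\sn{\rho_0-1}=0$.
All the $\rho_j$ are bounded by $3T$, and $\rho_1^2\le\rho_0\rho_2$ and $\rho_2^2\le\rho_0\rho_4$. With \eqref{e:fourth}, this gives
\begin{equation}\label{e:rho}
 \sn{\rho_2}\le cK/M,\qquad \sn{\rho_0/t}\le1/M .
\end{equation}
For smooth $a$,
\begin{equation}\label{e:split}
 C_t(t+\cA)a-a=\cL a+(\rho_0-1)a+C_t\cA a,\qquad |C_t\cA a|\le\|\cA a\|_\infty\,\rho_0/t .
\end{equation}
It therefore suffices to show that $\sn{\cL\se_k}$ tends to $0$ as $M\to\infty$.

For $\eta>0$, let $U$ be the set of sites at which both eigenvalues of $D^2\bar g$ have modulus at least $\eta$,
except that $U=\emptyset$ if $\|g\|_{C^3}>1/\eta$. For $x\in U$, Taylor's formula gives
\[
 \se_k(x')-\se_k(x)=\nabla\se_k(x)\cdot D^2\bar g(x)^{-1}\big(\nabla\bar g(x')-\nabla\bar g(x)\big)+O_{\eta,k}(|\theta|^2),
\]
with derivatives taken on $\T^2$. Hence $|\cL\se_k|\le c_{\eta,k}(|\cL\nabla\bar g|+\rho_2)$ on $U$.
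Applying \eqref{e:split} to $a=\partial_i\bar g$, and using \eqref{e:wardmean} and \eqref{e:rho}, we find
\begin{equation}\label{e:good}
 \sn{1_U\,\cL\se_k}\le c_{\eta,k}K/M .
\end{equation}

The matrix $D^2\bar g(x)$ is Gaussian, with mean and covariance bounded uniformly in $x$ and $M\ge1$. Its covariance on the space of symmetric matrices
is also uniformly non-degenerate, because of the modes in \eqref{e:g} with frequencies
\begin{equation}\label{e:three}
 2\pi e_1,\qquad 2\pi e_2,\qquad 2\pi(e_1+e_2).
\end{equation}
Thus $\omega(\eta)=\sup_{x,M}\mathbb P(x\notin U)$ tends to $0$ with $\eta$.
Outside $U$ we use $|\cL\se_k|^2\le|k|^2\rho_1^2\le|k|^2\rho_0\rho_2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:bad}
 \sn{1_{U^c}\,\cL\se_k}^2\le|k|^2\sn{\rho_2}\sn{1_{U^c}}\le c|k|^2K^{3/2}\omega(\eta)^{1/2}.
\end{equation}
Combine \eqref{e:good} and \eqref{e:bad}, and let $M\to\infty$ and then $\eta\to0$.
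\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:defect}]
Let $T=KM^2$ with $K\ge2$, and define
\[
 J(k)=T^2\int\big(1-\cos(k\cdot\theta)\big)\,\nu_T(d\theta),\qquad
 \Theta(k)=\frac{T^2}2\int(k\cdot\theta)^2\,\nu_T(d\theta).
\]
Since $\nu_T$ is a positive measure, $J(k)\le\Theta(k)$ for every $k$. By \eqref{e:fourth},
\begin{equation}\label{e:JTheta}
 \Lim\big(\Theta(k)-J(k)\big)\le cK^2|k|^4M^{-2}.
\end{equation}
By \eqref{e:wardmean} and \eqref{e:Dk} with $k=0$, we have $\hat\nu_T(0)\to1/T$. Thus \eqref{e:Dk} becomes
\begin{equation}\label{e:DJ}
 \E D_T(\se_k)=\Big(1+\frac{\lambda_k}T\Big)^2\Big(J(k)-\lambda_k+\frac{\lambda_k^2}{T+\lambda_k}\Big)+o(1).
\end{equation}
For each of the three frequencies \eqref{e:three}, it follows from Lemma~\ref{lem:drift}, \eqref{e:DJ} and \eqref{e:JTheta} that
$\Lim|\Theta(k)-\lambda_k|$ tends to $0$ as $M\to\infty$. Both $\Theta(k)$ and $\lambda_k$ are quadratic forms in $k$, and such a form is
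determined by its values at these three vectors. For fixed $K$, there are therefore numbers $\alpha_M$, tending to $0$ as $M\to\infty$, such that
$\Lim|\Theta(k)-\lambda_k|\le\alpha_M|k|^2$ for all $k$.

We now use $D_{2t_0}\le D_T$, and $J\le\Theta$ in \eqref{e:DJ}. For $|k|\le K_0M$, this gives
\[
 M^{-2}\Lim\E D_{2t_0}(\se_k)\le\Big(1+\frac{cK_0^2}K\Big)^2\Big(\alpha_MK_0^2+\frac{cK_0^4}K\Big).
\]
Letting $M\to\infty$ and then $K\to\infty$ completes the proof.
\end{proof}

\appendix
\section{Existence of regular slopes}\label{app:regular}

In this appendix, $V(s)=s^2/(2\beta)$ and $\varkappa=e^{-1/(2\beta)}$, and limits have their usual meaning.
Let $\Gamma\subset\Z^2$ be a sublattice of finite index $|\Gamma|$. Rotating edges by $\pi/2$ identifies $\Gamma$-periodic gradients with
\emph{flows}, that is, divergence-free integer vector fields $n$ on $\Z^2/\Gamma$. The \emph{class} of a flow is
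$[n]=\sum_x(n(x,x+e_1),n(x,x+e_2))$. It belongs to $\Gamma$, and $[n]/|\Gamma|$ is the rotated slope. For $a\in\Gamma$, let
\[
 W_\Gamma(a)=e^{\tau\cdot a}\sum_{[n]=a}\varkappa^{\sum_en_e^2},\qquad P_\Gamma(\tau)=\log\sum_{a\in\Gamma}W_\Gamma(a).
\]
For $\Gamma=\ell\Gamma_0$ with $\Gamma_0$ fixed and $\ell\to\infty$,
\begin{equation}\label{e:pressure}
 |\Gamma|^{-1}P_\Gamma\to\sigma^*\quad\text{locally uniformly}.
\end{equation}
Indeed, the bounds in Steps 1 and 2 of Proposition~\ref{prop:thermo}, with $q=0$ and without the mass term, show that
$|\Gamma|^{-1}\log W_\Gamma(a)\to\tau\cdot\xi-\sigma(\xi)$ whenever $a/|\Gamma|\to\xi$. Here we use that $\sigma$ is invariant under rotation by $\pi/2$.
Large values of $a/|\Gamma|$ are negligible, because $\sum_en_e^2\ge|a|^2/|\Gamma|$.

The first lemma adapts the double cover argument for matchings and Eulerian orientations; see \cite{CI} and the references there.

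\begin{lemma}\label{lem:cover}
Let $\Gamma'\subset\Gamma$ have index $2$, and write $W=W_\Gamma$. Then $W_{\Gamma'}\le W*W$ on $\Gamma'$, and for $a\in\Gamma$,
\[
 W_{\Gamma'}(2a)\ge W(a)^2-\sum_{b\ne0}W(a+b)W(a-b).
\]
\end{lemma}

\begin{proof}
Label the two preimages in $\Z^2/\Gamma'$ of each vertex of $\Z^2/\Gamma$ by $1$ and $2$. Call an edge \emph{twisted} if its lifts join different labels.
A flow on the cover is described by the sum $s$ and the difference $d$ of its values on the two sheets, and has weight $\prod_e\varkappa^{(s_e^2+d_e^2)/2}$.
Here $s$ is a flow of the same class. The difference $d\equiv s\pmod 2$ is defined on outgoing half-edges and sums to zero at each vertex.
Its values on the two halves of an edge are equal if the edge is twisted, and opposite otherwise.
Pairs of flows on $\Z^2/\Gamma$ have the same description, with no twisted edges.

By Jacobi's triple product formula, for $i\in\{0,1\}$ the series $\sum_{d\equiv i}\varkappa^{d^2/2}z^d$ is a positive multiple of $(z+z^{-1})^i$
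times a product of factors
\[
 (1+\rho z^2)(1+\rho z^{-2})=(1-\rho)^2+\rho(z+z^{-1})^2,\qquad\rho\in(0,1).
\]
It therefore equals $\sum_{r\equiv i}\alpha_r(z+z^{-1})^r$ with $\alpha_r\ge0$.
We may thus place $r_e\equiv s_e$ labelled strands on each edge $e$, with weight $\alpha_{r_e}$, and write $d_e$ as a sum of one sign per strand.
At a vertex with $2j$ strand ends, $j$ ends have each sign. We sum over the $j!$ ways of matching positive with negative ends, each with weight $1/j!$.

The matchings decompose the strands into loops. Given the matchings, a loop admits two sign assignments if it has an even number of
twisted edges, that is, if its class lies in $\Gamma'$. Otherwise it admits none. For pairs of flows, every loop admits two.
This proves the upper bound.

A loop configuration that is lost on the cover contains a loop of non-zero class, and reversing this loop changes $[d]$.
So at least half of its sign assignments as a pair of flows have $[d]\ne0$.
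Hence $(W*W)(2a)-W_{\Gamma'}(2a)\le2\sum_{b\ne0}W(a+b)W(a-b)$, which is the lower bound.
\end{proof}

Given a basis of $\Gamma$, let $|b|_\Gamma$ be the maximum norm of the coordinates of $b\in\Gamma$. On $\ell\Gamma$ we use $\ell$ times this basis. Set
\[
 \cN_\Gamma(a)=\sum_{b\ne0}e^{3|b|_\Gamma}\,\frac{W_\Gamma(a+b)}{W_\Gamma(a)} .
\]

\begin{lemma}\label{lem:criterion}
If $\cN_\Gamma(a)\le1/20$, then $\nabla\sigma^*(\tau)=a/|\Gamma|$.
\end{lemma}

\begin{proof}
Let $\eta=\cN_\Gamma(a)$ and $w(b)=W_\Gamma(a+b)/W_\Gamma(a)$. Choose $2\Gamma\subset\Gamma'\subset\Gamma$ with both indices equal to $2$.
Define $w'$ and $w''$ in the same way from $(\Gamma',2a)$ and $(2\Gamma,4a)$. By Lemma~\ref{lem:cover},
$w'\le(w*w)/(1-\eta^2)$, so that $\sum_{b\ne0}w'(b)\le3\eta$. A second application gives
$w''\le(w'*w')/(1-9\eta^2)\le2w^{*4}$. For $b\in2\Gamma\setminus\{0\}$ we have $|b|_{2\Gamma}\le|b|_\Gamma-1$.
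As $e^{3|\cdot|_\Gamma}$ is submultiplicative,
\[
 \cN_{2\Gamma}(4a)\le2e^{-3}\big((1+\eta)^4-1\big)\le\eta/2 .
\]
By iteration, the mean class $\nabla P_{2^j\Gamma}(\tau)$ equals $4^ja+O(2^j)$. The claim follows from \eqref{e:pressure} and convexity.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
By Alexandrov's theorem, $\nabla\sigma^*$ is differentiable at almost every $\tau_0$. Suppose that its derivative $S$ at $\tau_0$ is singular.
We claim that $\nabla\sigma^*(\tau_0)\in\Z^2$.

Fix $\eta>0$ with $6(e^{5\eta}-1)\le1/21$. Choose a lattice $\Gamma_0\subset\Z^2$, with basis $\gamma_1,\gamma_2$ and dual basis $\gamma_1^*,\gamma_2^*$, such that
\begin{equation}\label{e:basis}
 9|\Gamma_0|\sum_i\gamma_i^*\cdot S\gamma_i^*<\eta .
\end{equation}
This is possible because the left-hand side is continuous and invariant under dilation of the basis, and its infimum over real bases is $0$.
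For $\Gamma=\ell\Gamma_0$, let $a,a'$ be independent with law proportional to $W_\Gamma$, and let $a_i,a_i'$ be their coordinates.
Writing $\mathrm E$ for their expectation, set
\[
 \Xi_\ell(\tau)=\sum_i\log\mathrm E\cosh3(a_i-a_i')
 =\sum_i\Big[P_\Gamma\big(\tau+\tfrac3\ell\gamma_i^*\big)+P_\Gamma\big(\tau-\tfrac3\ell\gamma_i^*\big)-2P_\Gamma(\tau)\Big].
\]
Let $\chi_r=r^{-2}\chi((\cdot-\tau_0)/r)$, where $\chi$ is a smooth compactly supported probability density. By \eqref{e:pressure},
\[
 \lim_{\ell\to\infty}\int\chi_r\,\Xi_\ell=9|\Gamma_0|\sum_i\int\sigma^*\,(\gamma_i^*\cdot\nabla)^2\chi_r ,
\]
and as $r\to0$ this tends to the left-hand side of \eqref{e:basis}. Since $\Xi_\ell\ge0$, for every small $r$ and all $\ell$ large depending on $r$, we have
$\Xi_\ell(\tau)\le5\eta$ with $\chi_r$-probability at least $4/5$. For such $\tau$,
\[
 \mathrm E\big[e^{3|a-a'|_\Gamma}1_{a\ne a'}\big]\le3\sum_i\mathrm E\big[\cosh3(a_i-a_i')-1\big]\le\tfrac1{21}.
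\]
Hence $\cN_\Gamma\le1/20$ at some class, and Lemma~\ref{lem:criterion} gives $\ell\,\nabla\sigma^*(\tau)\in\Gamma_0/|\Gamma_0|$.

Using both $\ell$ and $\ell+1$, we find that $\nabla\sigma^*(\tau)\in\Gamma_0/|\Gamma_0|$ with $\chi_r$-probability at least $3/5$, for every small $r$.
This set is discrete and $\nabla\sigma^*$ is continuous. Thus $\nabla\sigma^*(\tau_0)\in\Gamma_0/|\Gamma_0|$, and
$\nabla\sigma^*=\nabla\sigma^*(\tau_0)$ on a set of positive density at $\tau_0$. This forces $S=0$.
But then \eqref{e:basis} holds with $\Gamma_0=\Z^2$, and repeating the argument proves the claim.

Consequently, $S$ is positive definite at almost every $\tau_0$ for which $u=\nabla\sigma^*(\tau_0)\notin\Z^2$.
By Legendre duality, $\sigma$ then has a second-order expansion at $u$, with gradient $\tau_0$ and Hessian $S^{-1}$.
In particular $u$ determines $\tau_0$, so only countably many such $\tau_0$ give $u\in\Q^2$. This proves the first assertion.

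Finally, $\nabla\sigma^*$ is continuous and onto, so the preimage of a non-empty open set disjoint from $\Z^2$ has positive measure.
On almost all of this preimage, $\nabla\sigma^*$ is injective, has an invertible derivative, and takes regular values.
The second assertion follows from the area formula.
\end{proof}

\end{document}
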